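\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{Extremals for the isoperimetric ratio in scalar-flat conformal classes via harmonic extensions and the Penrose inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

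\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Hang, Wang and Yan on the isoperimetric ratio of scalar-flat conformal metrics in dimensions $3\le n\le 7$, and in every dimension when the boundary has a non-umbilic point. Consequently extremal metrics exist in these cases. Our test functions concentrate at a boundary point. To control their energy we also prove Bray's conjectured mass inequality for zero area singularities, for $3\le n\le 7$.
\end{abstract}

\section{Introduction}

A classical inequality of Carleman \cite{Car} says that a function $u$ harmonic in the unit disk $D$ satisfies
\begin{equation}\label{carleman}
\int_D e^{2u}dx\le \frac1{4\pi}\Big(\int_{\de D}e^u d\sigma\Big)^2 .
\end{equation}
In other words, every flat metric on a disk obeys the Euclidean isoperimetric inequality. On multiply connected domains the best constant is strictly larger, and it is attained, as shown by Jacobs \cite{Jac}.

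Hang-Wang-Yan \cite{HWY1,HWY2} introduced the following counterpart of \eqref{carleman} in dimension $n\ge3$. Let $(M,g)$ be a smooth, compact, connected Riemannian $n$-manifold with non-empty boundary, and let
$$L_g=-\Delta_g+c_nR_g,\qquad c_n=\frac{n-2}{4(n-1)},$$
be its conformal Laplacian, with first Dirichlet eigenvalue $\lambda_1(L_g)$. Set
\begin{equation}\label{Theta}
\Theta(M,g):=\sup\left\{\frac{|M|_{\tilde g}^{1/n}}{|\de M|_{\tilde g}^{1/(n-1)}}\;:\;\tilde g\text{ conformal to }g,\ R_{\tilde g}=0\right\}.
\end{equation}
We write $B$ for the unit ball of $\R^n$, $\omega$ for the area of $\de B$, and $\Theta_0:=|B|^{1/n}\omega^{-1/(n-1)}$.

\begin{thmx}[\cite{HWY1,HWY2}]\label{thmHWY}
For the Euclidean ball the supremum in \eqref{Theta} equals $\Theta_0$. If $\lambda_1(L_g)>0$, then $\Theta_0\le\Theta(M,g)<\infty$, and the supremum is attained whenever
\begin{equation}\label{strict}
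\Theta(M,g)>\Theta_0 .
\end{equation}
\end{thmx}

Thus $\Theta_0$ is the level at which maximizing sequences can concentrate. It was conjectured in \cite{HWY2} that \eqref{strict} holds whenever $\lambda_1(L_g)>0$ and $(M,g)$ is not conformally diffeomorphic to $\bar B$. Jin-Xiong \cite{JX} proved this when $n\ge12$ and $\de M$ has a non-umbilic point, and when $n\ge10$, $\de M$ is umbilic and the Weyl tensor is non-zero at some boundary point. Chen-Jin-Ruan \cite{CJR} lowered these thresholds to $n\ge9$ and $n\ge7$, respectively. Gluck-Zhu \cite{GZ} treated Euclidean annuli with a small hole. To our knowledge the conjecture has not been settled in any dimension, even for domains in $\R^3$.

We approach it by the method which Mancini-Martinazzi \cite{MM} used for the fractional Moser-Trudinger inequality, and whose origins lie in \cite{CC,Sch}. One works with harmonic extensions and exceeds the concentration level with a function that looks like the standard bubble on a small scale and like a Green function on the scale of the domain. In \cite{MM} the gain is due to the Green function, and its positivity is evident. Here it competes with the local geometry of the boundary, and neither contribution has an evident sign. We determine both signs.

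The \emph{order of flatness} $d(x_0)\in\{1,2,\dots,\infty\}$ of a point $x_0\in\de M$ is the supremum of the integers $d$ such that some metric conformal to $g$ has the form $\delta_{ij}+O(|x|^d)$ in some smooth chart taking a neighborhood of $x_0$ onto a neighborhood of $0$ in $\overline{\R^n_+}=\{x_n\ge0\}$.

\begin{trm}\label{local}
Let $n\ge3$ and $\lambda_1(L_g)>0$. If $d(x_0)\le\frac{n-1}2$ for some $x_0\in\de M$, then \eqref{strict} holds and $\Theta(M,g)$ is attained.
\end{trm}

We have $d(x_0)=1$ at a non-umbilic point, and $d(x_0)\le2$ if the Weyl tensor is non-zero at $x_0$. Hence Theorem \ref{local} extends the results of \cite{JX,CJR} to all $n\ge3$ in the first case and to all $n\ge5$ in the second. In particular, in every dimension \eqref{strict} holds for each smooth bounded domain of $\R^n$ which has a boundary component other than a round sphere.

When the boundary is flatter than this, the problem becomes global. Our main result is the full conjecture up to dimension $7$.

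\begin{trm}\label{main}
Let $3\le n\le7$ and $\lambda_1(L_g)>0$. Then \eqref{strict} holds unless $(M,g)$ is conformally diffeomorphic to $\bar B$. In all cases $\Theta(M,g)$ is attained.
\end{trm}

The global information comes from general relativity. We call a connected, complete manifold $(N,\gamma)$ with compact boundary \emph{asymptotically flat} if the complement of a compact set is diffeomorphic to $\R^n\setminus B$, and in these coordinates $\de^j(\gamma-\delta)=O(|y|^{-a-j})$ for $j\le2$ and $R_\gamma=O(|y|^{-a'})$, with $a>\frac{n-2}2$ and $a'>n$. The ADM mass $m(\gamma)$ is normalized so that $(1+\frac m2|y|^{2-n})^{4/(n-2)}\delta$ has mass $m$. We use the Riemannian Penrose inequality of Bray and Bray-Lee (see also Huisken-Ilmanen \cite{HI}).

\begin{thmx}[\cite{Bray,BL}]\label{penrose}
Let $(N,\gamma)$ be asymptotically flat, with $3\le n\le7$ and $R_\gamma\ge0$. Assume that $\de N$, possibly disconnected, is minimal, and that no hypersurface enclosing it has smaller area. Then $m(\gamma)\ge\frac12(|\de N|/\omega)^{\frac{n-2}{n-1}}$.
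\end{thmx}

What we need is an inequality with no assumption on the boundary, namely the following.

\begin{trm}\label{zas}
Let $(N,\gamma)$ be asymptotically flat, with $3\le n\le7$, $R_\gamma\ge0$ and $\Sigma:=\de N\ne\emptyset$. Let $\ph$ be the harmonic function which vanishes on $\Sigma$ and tends to $1$ at infinity. Then
\begin{equation}\label{zasineq}
m\big(\ph^{\frac4{n-2}}\gamma\big)\ge-\frac2{(n-2)^2}\left(\frac1\omega\int_\Sigma|\nabla\ph|^{\frac{2(n-1)}n}d\sigma\right)^{\frac n{n-1}} .
\end{equation}
\end{trm}

Equality holds for $N=\R^n\setminus B$. Inequality \eqref{zasineq} is Bray's Riemannian ZAS (zero area singularity) inequality. For $n=3$ it was proved by Robbins \cite{Rob} for a single singularity, by inverse mean curvature flow. Bray-Jauregui \cite{BJ} deduced the general three-dimensional case from Theorem \ref{penrose} and an unproved statement, the conformal conjecture. Jauregui \cite{Jau} studied that conjecture by maximizing the least enclosing area among harmonic conformal factors. We use the reduction of \cite{BJ} and a variant of the maximization in \cite{Jau}. The new ingredient is a penalization by the Dirichlet energy of the harmonic extension, which forces the outermost minimizer to detach from $\Sigma$. This gives an approximate form of the conformal conjecture (Proposition \ref{horizon}), which suffices for \eqref{zasineq}.

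\medskip

We do not settle the case in which $n\ge8$ and $d(x_0)\ge\frac n2$ at every boundary point. The bound $n\le7$ is used only once, when Theorem \ref{penrose} is applied to an area-minimizing hypersurface.

\section{Proof of Theorem \ref{local}}\label{seclocal}

\subsection{Strategy of the proof}

Throughout the paper
$$p=\frac{2(n-1)}{n-2},\qquad q=\frac{2n}{n-2},\qquad s=p'=\frac{2(n-1)}n,\qquad q'=\frac{2n}{n+2},$$
$\nu$ is the \emph{inner} unit normal, and we omit the Riemannian measures from integrals. Let $\cP f$ be the solution of $Lu=0$ with boundary values $f$, and let $L^{-1}F$ be the solution of $LW=F$ vanishing on the boundary. Both operators preserve positivity, because $\lambda_1(L)>0$. Green's formula
\begin{equation}\label{green}
\int_{\de M}v\,\de_\nu W=\int_M(v\,LW-W\,Lv),\qquad W|_{\de M}=0,
\end{equation}
shows that $F\mapsto\de_\nu L^{-1}F$ is the adjoint of $\cP$. The metrics in \eqref{Theta} are $(\cP f)^{4/(n-2)}g$ with $f>0$, so that
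$$\Theta(M,g)^{\frac{n-2}2}=\sup_f\frac{\|\cP f\|_{L^q(M)}}{\|f\|_{L^p(\de M)}}=\sup_F\frac{\|\de_\nu L^{-1}F\|_{L^s(\de M)}}{\|F\|_{L^{q'}(M)}}.$$
Set $S_0:=\Theta_0^{(n-2)/2}$. To prove \eqref{strict} it is enough to find a metric in the conformal class and a function $F$ for which
$$\cJ_g(F):=\int_{\de M}|\de_\nu L_g^{-1}F|^s-S_0^s\|F\|_{L^{q'}}^s>0 .$$

On $\R^n_+$ we define
$$\rho:=|z+e_n|,\qquad U:=\rho^{2-n},\qquad W_0:=z_n\rho^{-n},\qquad F_0:=2n\rho^{-n-2}=2nU^{q-1}.$$
Then $\Delta U=0$ and $-\Delta W_0=F_0$, while $\de_nW_0=\rho^{-n}=U^{p-1}$ on $\de\R^n_+$. Hence
$$I_0:=\int_{\de\R^n_+}\rho^{2-2n}=\int_{\R^n_+}UF_0=2^{1-n}\omega .$$
The map $y=\Psi(z):=2\rho^{-2}(z+e_n)-e_n$ takes $\R^n_+$ onto $B$, and $\Psi^*\delta=4U^{4/(n-2)}\delta$. Therefore $\|U\|_{L^q}=S_0\|U\|_{L^p(\de\R^n_+)}$, and the equality case of H\"older's inequality gives $I_0=S_0^s\|F_0\|_{L^{q'}}^s$.

We will transplant a small perturbation of $F_0$ to $M$, at scale $\eps$ around $x_0$. The leading term of $\cJ$ is then a quadratic form in the first non-trivial Taylor polynomial of the metric (Proposition \ref{expansion}). Rather than evaluating this form, we identify it with a second variation on the ball, and prove that it is positive modulo diffeomorphisms (Proposition \ref{second}). Splitting off a conformal Killing deformation, and distinguishing cases by the order of flatness, are ideas used by Brendle-Chen \cite{BC} for the Yamabe problem with boundary.

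\subsection{The rescaled problem}\label{secrescale}

We regard trace-free symmetric tensors as endomorphisms. For a vector field $X$ we set
$$(\cD X)_{ij}:=\de_iX_j+\de_jX_i-\tfrac2n(\dive X)\delta_{ij}.$$
We call $X$ \emph{tangential} if it is tangent to the boundary.

\begin{lemma}\label{normalform}
Let $d\le d(x_0)$ be a positive integer. After a conformal change of $g$ there are coordinates $x\in B_2^+$ centered at $x_0$ in which
\begin{equation}\label{gauge}
g=e^h,\qquad \tr h=0,\qquad he_n=0\ \text{ on }\{x_n=0\},\qquad h=H+O(|x|^{d+1}),
\end{equation}
where $H$ is a homogeneous polynomial of degree $d$. If $d=d(x_0)$ and $A:=B_2^+\setminus \bar B_1^+$, then
\begin{equation}\label{nongauge}
\inf\Big\{\int_A|H-\cD X|^2\;:\;X\in H^1(A,\R^n),\ X_n=0\text{ on }\{x_n=0\}\Big\}>0 .
\end{equation}
\end{lemma}

\begin{proof}
Start with $g=\delta+O(|x|^d)$. Multiply $g$ by a function of $x'$ so that the boundary metric has determinant $1$. Pull back by $(x',x_n)\mapsto(x',0)+x_n\nu(x')$, and then divide by $(\det g)^{1/n}$, which now equals $1$ on the boundary. Each step preserves the form $\delta+O(|x|^d)$, and after a dilation we get \eqref{gauge}.

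Suppose that the infimum in \eqref{nongauge} is zero. By Korn's inequality \eqref{korn} it is attained, so $H=\cD X$ in $A$. For $n\ge3$ the third derivatives of $X$ are linear combinations of the second derivatives of $\cD X$ (see \cite{Dain}), hence $X$ is a polynomial. We may replace $X$ by its homogeneous part of degree $d+1$, which is still tangential. The map $x\mapsto x-X(x)$ preserves $\overline{\R^n_+}$ near $0$ and pulls $g$ back to $(1-\frac2n\dive X)\delta+O(|x|^{d+1})$. Thus $d(x_0)\ge d+1$.
\end{proof}

A smooth trace-free symmetric tensor $h$ on $\overline{\R^n_+}$ will be called \emph{admissible} if it has compact support and $he_n=0$ on the boundary. The metrics $e^{\tau h}$ then have the Euclidean volume form, boundary area form and unit normal. We write
$$L_{e^{\tau h}}=-\Delta+\tau L_1^h+\tau^2L_2^h+O(\tau^3),\qquad L_1^hv=\de_i(h_{ij}\de_jv)+c_n(\de_i\de_jh_{ij})v .$$
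For use in Section \ref{secglobal} we also introduce
\begin{equation}\label{G0}
G_0:=\frac{|z-e_n|^{2-n}-U}{2(n-2)},\qquad V:=U+(n-2)G_0=\frac{|z-e_n|^{2-n}+U}2 .
\end{equation}

\begin{lemma}\label{first}
If $h$ is admissible, then $\int_{\R^n_+}W_0L_1^hU=0$. If moreover $h=0$ near $e_n$, then $\int_{\R^n_+}G_0L_1^hV=0$.
\end{lemma}

\begin{proof}
If $v_1=0$ on the boundary, integration by parts gives $\int v_1L_1^hv_2=\int\langle h,T(v_1,v_2)\rangle$, where $T(v_1,v_2)$ is the symmetric trace-free part of $c_n\nabla^2(v_1v_2)-\nabla v_1\otimes\nabla v_2$. The form $T$ is bilinear and symmetric. If $v=a^{(2-n)/2}$ and $\nabla^2a$ is a multiple of the identity, direct differentiation shows that $T(v,v)=0$. Taking $a=\rho^2+tz_n$ and differentiating at $t=0$, we get $T(W_0,U)=0$. Taking $a=|z\pm e_n|^2$ and subtracting, we get $T(G_0,V)=0$.
\end{proof}

Assume now that $g$ is as in \eqref{gauge} and that $h=O(|x|^d)$ for a real number $d\in[1,\frac n2)$. We work on $M_\eps:=(M,\eps^{-2}g)$, with conformal Laplacian $L$ and coordinates $z=x/\eps$. In these coordinates the metric is $e^{h_\eps}$, where $h_\eps(z)=h(\eps z)$. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. On $M_\eps$ we let $\rho=|z+e_n|$ in $B^+_{1/\eps}$ and $\rho=1/\eps$ elsewhere, and we set
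$$\eta(z):=\chi(\eps z),\qquad\theta:=(\eps\rho)^d,\qquad Ev:=L(\eta v)+\eta\Delta v .$$
The symbol $\cO(m)$ stands for a linear differential operator $T$, with coefficients supported in $\overline{B^+_{1/\eps}}$, such that
$$|Tv|\le C(\eps\rho)^m\sum_{j\le2}\rho^{j-2}|\nabla^jv| .$$
We have $|\nabla^jh_\eps|\le C_j\theta\rho^{-j}$, and $\eps\rho$ is comparable to $1$ where $\eta\ne1$. It follows that
\begin{equation}\label{E1}
E=\cO(d),\qquad\eta E=L_1^{\eta h_\eps}+\cO(2d).
\end{equation}
If $d$ is the integer in \eqref{gauge} and $\tau:=\eps^d$, we have more precisely
\begin{equation}\label{E2}
E=\tau L_1^{\eta H}+\cO(d+1),\qquad\eta E=L_1^{\eta h_\eps}+\tau^2L_2^{\eta H}+\cO(2d+1).
\end{equation}

Let $\mathcal A$ be the space of functions $\psi$ on $\R^n_+$ such that $\psi\circ\Psi^{-1}\in C^\infty(\bar B)$ and $\int UF_0\psi=0$. Let $\|\cdot\|$ denote the norm of $L^2(\rho^{-2n}dz)$, which corresponds to a multiple of the norm of $L^2(B)$. For $h$ admissible and $\psi\in\mathcal A$ we put
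$$w_1:=(-\Delta)^{-1}\big(F_0\psi-L_1^hW_0\big),$$
with Dirichlet conditions on $\de\R^n_+$, and we define
\begin{equation}\label{defQ}
Q(h,\psi):=-\int_{\R^n_+}\big(W_0L_2^hU+w_1L_1^hU\big)+\frac{s-1}2\int_{\de\R^n_+}\rho^2(\de_nw_1)^2-\frac{q'-1}2\int_{\R^n_+}UF_0\psi^2 .
\end{equation}

\begin{prop}\label{expansion}
Let $\psi\in\mathcal A$.
\begin{itemize}
\item[(i)] If $h$ is admissible and $F_\tau=F_0(1+\tau\psi+O(\tau^2))$ uniformly on $\R^n_+$, then as $\tau\to0$
$$\cJ_{e^{\tau h}}(F_\tau)=s\tau^2Q(h,\psi)+o(\tau^2).$$
\item[(ii)] If \eqref{gauge} holds with $2d\le n-1$, then as $\eps\to0$
$$\cJ_{\eps^{-2}g}\big(\eta F_0(1+\eps^d\psi)\big)=s\eps^{2d}Q(\eta H,\psi)+O(r_\eps),\qquad r_\eps:=\int_1^{1/\eps}(\eps r)^{2d+1}r^{-n}dr .$$
Here $r_\eps=o(\eps^{2d})$ if $2d<n-1$, and $r_\eps=O(\eps^{2d})$ if $2d=n-1$.
\end{itemize}
\end{prop}

\begin{proof}
For every real $k$, Taylor's formula gives
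\begin{equation}\label{taylor}
|k|^s=\rho^{2-2n}+sU(k-\rho^{-n})+\tfrac{s(s-1)}2\rho^2(k-\rho^{-n})^2+O\big(\rho^{n+2}|k-\rho^{-n}|^3\big).
\end{equation}

(i) Through $\Psi$ this is a regular perturbation problem on $\bar B$. Therefore $W:=L_{e^{\tau h}}^{-1}F_\tau$ and $k:=\de_nW$ satisfy
$$W=W_0+\tau w_1+O(\tau^2\rho^{1-n}),\qquad k=\rho^{-n}+\tau\de_nw_1+O(\tau^2\rho^{-n}),$$
with $\de_nw_1=O(\rho^{-n})$. By \eqref{green} and Lemma \ref{first},
$$\int_{\de\R^n_+}U(k-\rho^{-n})=\int U(F_\tau-F_0)-\tau^2\int\big(W_0L_2^hU+w_1L_1^hU\big)+O(\tau^3).$$
Since $F_0^{q'}$ is a multiple of $UF_0$ and $\int UF_0\psi=0$, we also have
\begin{equation}\label{normF}
S_0^s\|F_\tau\|_{L^{q'}}^s=I_0+s\int U(F_\tau-F_0)+\tfrac{s(q'-1)}2\tau^2\int UF_0\psi^2+O(\tau^3).
\end{equation}
It remains to integrate \eqref{taylor} and subtract \eqref{normF}.

(ii) Let $\tau=\eps^d$, $F=\eta F_0(1+\tau\psi)$, $W=L^{-1}F$ and $k=\de_\nu W$. Let $w_1$ be associated with $(\eta H,\psi)$. Lemma \ref{linear}, with $a=n-d$ and with $a=n-\frac12$, and Schauder estimates give
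\begin{equation}\label{w1}
|\nabla^jw_1|\le C\rho^{d+1-n-j}\quad(j\le2),\qquad|\nabla w_1|\le C\eps^{\frac12-d}\rho^{\frac12-n}\qquad\text{in }\R^n_+ .
\end{equation}
The remainder $w_2:=W-\eta W_0-\tau\eta w_1$ vanishes on $\de M$, and by \eqref{E2}
$$Lw_2=-EW_0+\tau\eta L_1^{\eta H}W_0-\tau Ew_1=O\big((\eps\rho)^{d+1}\rho^{-n-1}\big).$$
Since $d+1<n$, Lemma \ref{linear} yields $\rho^{-1}|w_2|+|\nabla w_2|\le C(\eps\rho)^{d+1}\rho^{-n}$.

Notice that $\eps^{n-1}+\tau^3\le Cr_\eps$. The part of the boundary outside $B^+_{1/(2\eps)}$ contributes $O(\eps^{n-1})$ to each of $\int|k|^s$, $\int\eta Uk$ and $I_0$. The same is true for $\tau^2\int\rho^2(\de_nw_1)^2$, by the second bound in \eqref{w1}. Integrating \eqref{taylor} over the remaining part, we find
$$\int_{\de M_\eps}|k|^s=I_0+s\Big(\int_{\de M_\eps}\eta Uk-I_0\Big)+\tfrac{s(s-1)}2\tau^2\int_{\de\R^n_+}\rho^2(\de_nw_1)^2+O(r_\eps).$$
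By \eqref{green}, \eqref{E2}, and Lemma \ref{first} applied to $\eta h_\eps$,
$$\int_{\de M_\eps}\eta Uk-I_0=-\int W\,EU+O(\eps^n)=-\tau^2\int\big(W_0L_2^{\eta H}U+w_1L_1^{\eta H}U\big)+O(r_\eps).$$
Finally the cut-off $\eta$ changes \eqref{normF} by $O(\eps^n)$, and (ii) follows.
\end{proof}

\subsection{The main estimate and completion of the proof}

\begin{prop}\label{second}
There are constants $c,C>0$, depending only on $n$, with the following property. For every admissible $h$ there exist $\psi\in\mathcal A$ and a smooth tangential vector field $Z$ on $\overline{\R^n_+}$ such that
$$\|\psi\|\le C\|h\|,\qquad Q(h,\psi)\ge c\int_{\R^n_+}\rho^{1-2n}|h-\cD Z|^2 .$$
\end{prop}

\begin{proof}
We use $\Psi$ to transport $h$ to $\bar B$. This preserves pointwise norms of endomorphisms and commutes with $\cD$.

\emph{Step 1: a Lagrangian.} Let $b:=\frac12(1-|y|^2)$. For a metric $\gamma$ on $\bar B$ set
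$$\mathcal I(\gamma):=\frac{\log|B|_\gamma}n-\frac{\log|\de B|_\gamma}{n-1},\qquad\mathcal L(\gamma):=\mathcal I(\gamma)-\frac1{2(n-1)\omega}\int_Bb\,R_\gamma\,dy .$$
The multiplier $b$ appears in the work of Miao-Tam \cite{MT}. The variation of the scalar curvature at $\delta$ is $\dot R=\de_i\de_j\dot\gamma_{ij}-\Delta\tr\dot\gamma$, and two integrations by parts give
$$\int_Bb\dot R=(n-1)\int_B\tr\dot\gamma-\int_{\de B}\big(\tr\dot\gamma-\dot\gamma(y,y)\big).$$
This identity says that $\delta$ is a critical point of $\mathcal L$. Hence the second derivative of $\mathcal L$ along a smooth curve starting at $\delta$ depends only on the initial velocity.

\emph{Step 2: decomposition of $h$.} Let $X$ minimize $\|h-\cD X\|_{L^2(B)}$ over $H^1(B,\R^n)$. By \eqref{korn} a minimizer exists, it is smooth on $\bar B$, and we can take $\|X\|_{H^1}\le C\|h\|_{L^2}$. The tensor $k:=h-\cD X$ satisfies
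\begin{equation}\label{TT}
\tr k=0,\quad\dive k=0\quad\text{in }B,\qquad ky=0\quad\text{on }\de B .
\end{equation}
Adding a translation and a dilation to $X$, we may assume that $\phi:=X\cdot y|_{\de B}$ has an expansion $\phi=\sum_{l\ge2}\phi_l$ in spherical harmonics. Define the harmonic function
$$v:=\sum_{l\ge2}a_l|y|^l\phi_l\Big(\frac y{|y|}\Big),\qquad a_l:=-\frac{(n-2)(2l+n)}{2n}.$$
Extend $v$ and $k$ smoothly to $\R^n$, keeping $\tr k=0$, and put
$$\gamma_\tau:=(1+\tau v)^{\frac4{n-2}}e^{\tau k},\qquad\Phi_\tau:=\mathrm{id}+\tau X .$$
The curve $\Phi_\tau^*\gamma_\tau$ has initial velocity $h+\frac4{n-2}\tilde v\,\delta$, where $\tilde v:=v+\frac{n-2}{2n}\dive X$.

\emph{Step 3: the value of $\mathcal L$ on this curve.} By \eqref{TT} we have $R_{e^{\tau k}}=-\frac14\tau^2|\nabla k|^2+O(\tau^3)$ in $B$; see e.g.\ the expansion of the scalar curvature in \cite{Bre}. The term of order $\tau$ in $R_{\gamma_\tau}$ is a smooth function vanishing on $\bar B$. Hence
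\begin{equation}\label{Rtau}
R_{\gamma_\tau}\circ\Phi_\tau=\tau^2\Big(c_n^{-1}k_{ij}\de_i\de_jv-\frac14|\nabla k|^2\Big)+O(\tau^3)\quad\text{in }B .
\end{equation}
Using \eqref{TT} again, we get $\int_Bb\,k_{ij}\de_i\de_jv=\int_By_ik_{ij}\de_jv=0$.

The volume form of $\gamma_\tau$ does not involve $k$. The area form of $\Phi_\tau(\de B)$ involves $k$ only through the factor $\langle e^{-\tau k}\nu_\tau,\nu_\tau\rangle^{1/2}$, where $\nu_\tau$ is the Euclidean normal. The field $ky$ is divergence-free and vanishes on $\de B$, so the radial derivative of $\langle ky,y\rangle$ vanishes on $\de B$ as well. The factor in question is therefore $1+O(\tau^3)$.

Now $\Phi_\tau(\de B)$ is the radial graph of $1+\tau\phi+O(\tau^2)$. The $O(\tau^2)$ term does not affect $\mathcal I$ to second order, because the ball is critical for the Euclidean isoperimetric ratio. Omitting it, we find that volume and area are multiplied by $1+\tau^2\omega^{-1}\sum_l\mu_l\|\phi_l\|_{L^2}^2+O(\tau^3)$, where
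\[
\begin{aligned}
\mu_l&=\tfrac{n(n-1)}2+nqa_l+\tfrac{nq(q-1)}{2(2l+n)}a_l^2&&\text{for the volume,}\\
\mu_l&=\tfrac{(n-1)(n-2)+l(l+n-2)}2+p(l+n-1)a_l+\tfrac{p(p-1)}2a_l^2&&\text{for the area.}
\end{aligned}
\]
Dividing these by $n$ and by $n-1$, respectively, and subtracting, we obtain
$$-(l-1)\left(\frac{l+n-1}{2(n-1)}+\frac{2a_l}{n-2}+\frac{2n\,a_l^2}{(n-2)^2(2l+n)}\right)=\frac{(n-2)\,l(l-1)}{2n(n-1)} .$$
Altogether, $\mathcal L(\Phi_\tau^*\gamma_\tau)=\log\Theta_0+\tau^2\mathcal Q+O(\tau^3)$, with
\begin{equation}\label{calQ}
\mathcal Q=\frac1{8(n-1)\omega}\int_Bb|\nabla k|^2+\frac{n-2}{2n(n-1)\omega}\sum_{l\ge2}l(l-1)\|\phi_l\|_{L^2}^2 .
\end{equation}

\emph{Step 4: choice of $\psi$.} Let $u_\tau$ solve $L_{e^{\tau h}}u_\tau=0$ in $B$, with $u_\tau=1+\tau\tilde v$ on $\de B$. By \eqref{Rtau}, $\tilde v$ solves the linearized equation, so that $u_\tau=1+\tau\tilde v+O(\tau^2)$. The scalar-flat metrics $u_\tau^{4/(n-2)}e^{\tau h}$ therefore have the same initial velocity as $\Phi_\tau^*\gamma_\tau$. Since $\mathcal L=\mathcal I$ on them, Steps 1 and 3 give
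$$\frac{\|u_\tau\|_{L^q(B)}}{\|u_\tau\|_{L^p(\de B)}}=S_0\Big(1+\frac{n-2}2\tau^2\mathcal Q+o(\tau^2)\Big).$$
By \eqref{green} and H\"older's inequality, this quotient is at most $\|\de_\nu L_{e^{\tau h}}^{-1}F\|_{L^s}/\|F\|_{L^{q'}}$ with $F=u_\tau^{q-1}$. On $\R^n_+$ this $F$ corresponds to a multiple of $F_0(1+\tau\psi+O(\tau^2))$, where $\psi:=(q-1)\tilde v\circ\Psi$. We have $\int_B\tilde v=0$, so $\psi\in\mathcal A$. Proposition \ref{expansion}(i) now yields
$$Q(h,\psi)\ge\frac{n-2}2I_0\mathcal Q .$$
Moreover $\|v\|_{L^2(B)}\le C\|\phi\|_{H^{1/2}}\le C\|X\|_{H^1}$, whence $\|\psi\|\le C\|h\|$.

\emph{Step 5: coercivity.} Let $Y$ be the harmonic extension of the field $\phi y$. Then $Z:=X-Y$ is tangential, and $\sigma:=h-\cD Z=k+\cD Y$. By \eqref{TT}, $k$ has mean zero, so \eqref{poincare} applies to it. Integrating $\Delta|\nabla Y|^2=2|\nabla^2Y|^2$ against $b$, we get
$$\int_B\big(2b|\nabla^2Y|^2+n|\nabla Y|^2\big)=\int_{\de B}|\nabla Y|^2\le C\|\phi\|_{H^1(\de B)}^2 .$$
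Thus \eqref{calQ} implies $\int_B(b|\nabla\sigma|^2+|\sigma|^2)\le C\mathcal Q$. We conclude by Lemma \ref{hardy}, because $|y+e_n|=2/\rho$ and $dy=2^n\rho^{-2n}dz$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{local} (completed).}
Apply Lemma \ref{normalform} with $d=d(x_0)$ and set $H_R:=\chi(\cdot/R)H$ for $R\ge4$. Since $2d<n$, the norms $\|H_R\|$ are bounded. We use Proposition \ref{second}, and then \eqref{nongauge} on each half-annulus $2^jA\subset B_{R/2}$. This gives $\psi_R\in\mathcal A$ such that
\begin{equation}\label{dyadic}
\|\psi_R\|\le C,\qquad Q(H_R,\psi_R)\ge c\sum_{1\le2^j\le R/4}2^{j(2d+1-n)} .
\end{equation}
Let $w_R:=-(-\Delta)^{-1}L_1^{H_R}W_0$. Expanding \eqref{defQ}, we have
$$Q(H_R,\psi)=Q(H_R,0)+\int_{\R^n_+}F_0\psi\,\xi_R+Q(0,\psi),\qquad\xi_R:=(s-1)\cP(\rho^2\de_nw_R)-(-\Delta)^{-1}L_1^{H_R}U .$$
By Lemma \ref{linear}, uniformly in $R$,
$$\rho^{-1}|w_R|+|\nabla w_R|\le C\rho^{d-n},\qquad|\xi_R|\le C\rho^dU .$$
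By dominated convergence in the representation formulas, $w_R$, $\nabla w_R$ and $\xi_R$ converge pointwise as $R\to\infty$. Since $2d<n$, it follows that $\xi_R/U$ converges in the norm $\|\cdot\|$.

\emph{Case $2d<n-1$.} The integrands in $Q(H_R,0)$ are bounded by $C\rho^{2d+1-2n}$ in $\R^n_+$ and by $C\rho^{2d+2-2n}$ on the boundary. Both bounds are integrable, so $Q(H_R,0)$ converges as $R\to\infty$. Hence
$$\sup_{R'\ge R}|Q(H_{R'},\psi_R)-Q(H_R,\psi_R)|\to0\quad\text{as }R\to\infty .$$
By \eqref{dyadic} we can fix $R$ so that $Q(H_{1/\eps},\psi_R)\ge c/2$ for all small $\eps$. Proposition \ref{expansion}(ii) with $\psi=\psi_R$ then gives $\cJ>0$ for small $\eps$.

\emph{Case $2d=n-1$.} We have $Q(0,\psi)\le0$ by Theorem \ref{thmHWY} and Proposition \ref{expansion}(i). So \eqref{dyadic} yields $Q(H_R,0)\ge c\log R-C$. Proposition \ref{expansion}(ii) with $\psi=0$ gives $\cJ\ge\eps^{n-1}(c\log\frac1\eps-C)$, which is positive for small $\eps$.

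In both cases \eqref{strict} holds, and Theorem \ref{thmHWY} provides an extremal. \hfill$\square$

\section{Proof of Theorem \ref{zas}}

For $f\in L^1(\Sigma)$ let
$$\cH f(y)=\int_\Sigma\Pi(y,\xi)f(\xi)\,d\sigma(\xi)$$
be the harmonic extension of $f$ which vanishes at infinity, and set $u_f:=\ph+\cH f$. We attach an open collar $N_-$ to $N$ along $\Sigma$ and extend $\gamma$ smoothly to it. Let $t$ be the signed distance from $\Sigma$, positive in $N$. Let $Y$ be a smooth compactly supported vector field equal to $\nabla t$ near $\Sigma$.

An \emph{enclosure} is a bounded set $D\supset N_-$ of finite perimeter in $N\cup N_-$. It is \emph{strict} if it contains a neighborhood of $\Sigma$. For $f\ge0$ we define
$$\alpha(f):=\inf\Big\{\int_{\de^*D}u_f^p\,d\sigma\;:\;D\text{ strict enclosure}\Big\}.$$
This is the least area needed to enclose $\Sigma$ in the metric $u_f^{4/(n-2)}\gamma$. We refer to \cite{Giu,Mag} for the theory of sets of finite perimeter.

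\begin{prop}\label{horizon}
For every $\delta\in(0,\frac12)$ there is a continuous $f>0$ on $\Sigma$ such that $\alpha(f)$ is attained by a strict enclosure and
\begin{equation}\label{almost}
\alpha(f)\ge\int_\Sigma f^p-C_0\delta ,
\end{equation}
where $C_0$ depends only on $(N,\gamma)$.
\end{prop}

We obtain $f$ by maximizing
$$J(f):=\alpha(f)-(1-\delta)\int_\Sigma f^p-\kappa\int_N|\nabla u_f|^2\quad\text{over}\quad\mathcal C:=\{f\in H^{\frac12}(\Sigma):\delta\le f\le\Lambda\}.$$
The constants $\kappa\in(0,\delta]$ and $\Lambda>1$ will be fixed in Lemma \ref{sign}. In this section $C_0$ denotes constants depending only on $(N,\gamma)$, while $C$ may also depend on $\delta$, $\kappa$ and $\Lambda$.

For $f\in\mathcal C$ we have $\delta\le u_f\le\Lambda$, and $|\nabla u_f|\le C|y|^{1-n}$ in the end. Hence all sufficiently large coordinate spheres are mean convex for all the metrics $u_f^{4/(n-2)}\gamma$. When minimizing area we may therefore confine the enclosures to a fixed bounded set.

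\begin{lemma}\label{lip}
For $r>1$ and $f,f'\in\mathcal C$ we have $|\alpha(f)-\alpha(f')|\le C_r\|f-f'\|_{L^r(\Sigma)}$.
\end{lemma}

\begin{proof}
For small $a>0$ let $D_a$ minimize $\int_{\de^*D}u_f^p$ among the enclosures containing $\{t<a\}$. The minimum tends to $\alpha(f)$ as $a\to0$. Comparing $D_a$ with $D_a\cup B_\varrho(y)$, we get $\sigma(\de^*D_a\cap B_\varrho(y))\le C\varrho^{n-1}$, with $C$ independent of $a$ and $f$. So the area measures of the $\de^*D_a$ are Carleson measures with bounded norms. The Carleson embedding theorem \cite[Ch.~II, \S2]{Ste} gives
$$\int_{\de^*D_a}|u_{f'}^p-u_f^p|\le C\|\cH(f'-f)\|_{L^r(\de^*D_a)}\le C_r\|f'-f\|_{L^r(\Sigma)} .$$
Let $a\to0$, and then exchange the roles of $f$ and $f'$.
\end{proof}

\begin{lemma}\label{reg}
The functional $J$ has a maximizer $f\in\mathcal C$, which satisfies \eqref{almost} and $\|f\|_{L^p}\le C_0$. The function $u:=u_f$ is continuous up to $\Sigma$, and its weak normal derivative $\de_\nu u$ belongs to $L^r(\Sigma)$ for every $r<\infty$. Moreover
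\begin{equation}\label{dtu}
\de_tu-\cH(\de_\nu u)\to0\quad\text{uniformly as }t\to0^+ .
\end{equation}
\end{lemma}

\begin{proof}
In the end we have $u_f\le1+C_0\|f\|_{L^p}|y|^{2-n}$. Using the sphere $|y|=R$ as a competitor, we get $\alpha(f)\le C_0(R^{n-1}+R^{1-n}\|f\|_{L^p}^p)$. For a suitable fixed $R$ this gives
$$\alpha(f)\le C_0+\frac14\int_\Sigma f^p .$$
In particular maximizing sequences are bounded in $H^{1/2}(\Sigma)$, and by Lemma \ref{lip} a maximizer $f$ exists. Comparing with the constant function $\delta$, we find $J(f)\ge-C_0\delta$. This gives first $\|f\|_{L^p}\le C_0$ and then \eqref{almost}.

Let $w\in C^\infty(\Sigma)$, $\lambda\in\R$ and $f_\lambda:=\max\{\delta,\min\{f+\lambda w,\Lambda\}\}$. Then $f_\lambda\in\mathcal C$ and $|f_\lambda-f|\le|\lambda w|$. Truncating $u_{f+\lambda w}$ at the levels $\delta<1<\Lambda$ shows that $\int|\nabla u_{f_\lambda}|^2\le\int|\nabla u_{f+\lambda w}|^2$. Since $J(f_\lambda)\le J(f)$, Lemma \ref{lip} implies
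$$\kappa\int_N\big(|\nabla u_{f+\lambda w}|^2-|\nabla u|^2\big)\ge-C_r|\lambda|\,\|w\|_{L^{r'}} .$$
The left-hand side equals $-2\kappa\lambda\langle\de_\nu u,w\rangle+O(\lambda^2)$. Hence $\de_\nu u\in L^r(\Sigma)$. By the estimates for the Neumann problem, $u$ is in $W^{1,r}$ up to $\Sigma$, and taking $r>n$ we see that $u$ is continuous.

The function $\zeta:=Yu-\cH(\de_\nu u)$ satisfies $\Delta\zeta=[\Delta,Y]u$. The commutator has order two and compact support, so the right-hand side is controlled in $W^{-1,r}$ by a local $W^{1,r}$-norm of $u$. For smooth Neumann data $\zeta$ vanishes on $\Sigma$, and the estimates for the Dirichlet problem bound it in $W^{1,r}$ near $\Sigma$. Approximating $\de_\nu u$ in $L^r$ by smooth functions, we conclude that $\zeta\in W^{1,r}$ has zero trace also in our case. For $r>n$ this is \eqref{dtu}.
\end{proof}

From now on $f$ and $u$ are as in Lemma \ref{reg}. The flow of $Y$ turns every enclosure into a strict one. Since $u$ is continuous, $\alpha(f)$ is therefore the minimum of $\int_{\de^*D}u^p$ over \emph{all} enclosures. The same holds for every continuous element of $\mathcal C$. The union of two minimizing enclosures is minimizing, so there is a largest one, which we call $D$.

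Let $D'$ be any minimizing enclosure, and let $D''$ differ from it in a compact subset of a small ball $B_\varrho$. The divergence theorem for $\nabla t$ shows that replacing $D''$ by $D''\cup N_-$ increases the perimeter by at most $C\varrho^n$. By the uniform continuity of $u$, it follows that
\begin{equation}\label{quasimin}
\mathrm{Per}(D';B_\varrho)\le(1+o(1))\,\mathrm{Per}(D'';B_\varrho)+C\varrho^n\quad\text{as }\varrho\to0,
\end{equation}
uniformly in $D'$. Consequently the usual density estimates hold, and for the standard representative of $D'$ we have $\sigma(\de D'\setminus\de^*D')=0$.

Our aim is to show that the compact set $T:=\de D\cap\Sigma$ is empty. Observe that $T\subset\de D'$ for every minimizing $D'$, because $N_-\subset D'\subset D$.

\begin{lemma}\label{balayage}
There is an open neighborhood $T'\subset\Sigma$ of $T$ such that
$$\int_{\de^*D'}u^{p-1}\cH w\,d\sigma\ge\Big(1-\frac\delta2\Big)\int_\Sigma f^{p-1}w\,d\sigma$$
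for every minimizing enclosure $D'$ and every non-negative $w\in C_c^\infty(T')$.
\end{lemma}

\begin{proof}
By Fubini's theorem the left-hand side equals
$$\int_{\Sigma\cap\de D'}f^{p-1}w\,d\sigma+\int_\Sigma w(\xi)\Big(\int_{\de^*D'\setminus\Sigma}u(y)^{p-1}\Pi(y,\xi)\,d\sigma(y)\Big)d\sigma(\xi).$$
We have $\dist(\xi,\de D')\le\dist(\xi,T)$. So it suffices to prove that
\begin{equation}\label{blowup}
\liminf_{j\to\infty}\int_{\de^*D_j\setminus\Sigma}\Big(\frac{u(y)}{f(\xi_j)}\Big)^{p-1}\Pi(y,\xi_j)\,d\sigma(y)\ge1
\end{equation}
whenever the $D_j$ are minimizing, $\xi_j\in\Sigma$, and $0<t_j:=\dist(\xi_j,\de D_j)\to0$.

Dilate Fermi coordinates centered at $\xi_j$ by the factor $1/t_j$. By \eqref{quasimin}, along a subsequence the sets $D_j$ converge to a set $D_\infty\subset\R^n$ which locally minimizes perimeter. It contains $\{y_n<0\}\cup B_1$, and by the density estimates its boundary meets $\de B_1$. A non-trivial minimizing set which contains a half-space is itself a half-space \cite[Ch.~17]{Giu}. Hence $D_\infty=\{y_n<1\}$.

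After the dilation, $u/f(\xi_j)\to1$ locally uniformly, and $t_j^{n-1}\Pi(\cdot,\xi_j)$ converges locally uniformly in $\R^n_+$ to the Poisson kernel $2\omega^{-1}y_n|y|^{-n}$. The integral of this kernel over $\{y_n=1\}$ is $1$. So \eqref{blowup} follows from the lower semicontinuity of the perimeter.
\end{proof}

Fix $K>0$ such that $pK>\max_\Sigma|\Delta t|$.

\begin{lemma}\label{sign}
If $\Lambda$ is large enough and $\kappa\le\min\{\delta,p\delta^{p-1}/(4K)\}$, then $\de_\nu u\le-Kf$ a.e.\ in $T'$.
\end{lemma}

\begin{proof}
We first consider the set $\{f=\Lambda\}$. Let $\ph_a$ be harmonic in $\{0<t<a\}$, equal to $0$ on $\Sigma$ and to $1$ on $\{t=a\}$. Fix $a$ so small that $\de_\nu\ph_a\ge2K$. Since $\|f\|_{L^p}\le C_0$, on $\{t=a\}$ the function $u$ is bounded by a constant depending only on $(N,\gamma)$. We choose $\Lambda>1$ larger than twice this constant. By the maximum principle,
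$$u\le\Lambda\big(1-\tfrac12\ph_a\big)\quad\text{in }\{0<t<a\}.$$
By \eqref{dtu} and Fatou's theorem, $\de_tu\to\de_\nu u$ along almost every normal geodesic. Hence $\de_\nu u\le-K\Lambda$ a.e.\ in $\{f=\Lambda\}$.

Now let $w\ge0$ be smooth, with compact support in the open set $T'\cap\{f<\Lambda\}$. For small $\lambda>0$ we have $f+\lambda w\in\mathcal C$. Let $D_\lambda$ be a minimizing enclosure for $f+\lambda w$. By convexity,
$$\alpha(f+\lambda w)\ge\alpha(f)+p\lambda\int_{\de^*D_\lambda}u^{p-1}\cH w .$$
Along a sequence $\lambda\to0$ the sets $D_\lambda$ converge to a minimizing enclosure for $f$. We divide the inequality $J(f+\lambda w)-J(f)\le0$ by $\lambda$ and pass to the limit, using lower semicontinuity and Lemma \ref{balayage}. The result is
$$\frac{p\delta}2\int_\Sigma f^{p-1}w+2\kappa\int_\Sigma w\,\de_\nu u\le0 .$$
Since $f^{p-1}\ge\delta^{p-2}f$ and $w$ is arbitrary, the lemma follows.
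\end{proof}

\begin{proof}[Proof of Proposition \ref{horizon}]
Suppose that $T\neq\emptyset$. By Lemma \ref{sign} and \eqref{dtu} we have $\limsup_{y\to\xi}\de_tu(y)\le-Kf(\xi)$ for every $\xi\in T$. Hence $T$ has a neighborhood $\mathcal U$ in $N$ such that
$$\dive(u^p\nabla t)=u^{p-1}(p\,\de_tu+u\Delta t)<0\quad\text{in }\mathcal U\cap\{t>0\}.$$
For small $a>0$ the set $\{t<a\}\setminus D$ has positive measure and is contained in $\mathcal U$. For almost every such $a$, the divergence theorem for the continuous Sobolev field $u^p\nabla t$ gives
$$\int_{\de^*(D\cup\{t<a\})}u^p-\int_{\de^*D}u^p\le\int_{\{t<a\}\setminus D}\dive(u^p\nabla t)<0 .$$
This contradicts the minimality of $D$. So $T=\emptyset$, that is, $D$ is strict. Estimate \eqref{almost} was proved in Lemma \ref{reg}.
\end{proof}

\noindent\emph{Proof of Theorem \ref{zas} (completed).}
We now argue as in \cite{BJ}. Let $f$ and $D$ be given by Proposition \ref{horizon}. The metric $\gamma_f:=u_f^{4/(n-2)}\gamma$ is smooth in the interior of $N$ and has non-negative scalar curvature. Since $n\le7$ and $D$ is strict, $\de D$ is a smooth minimal hypersurface for $\gamma_f$. Its area is $\alpha(f)$, and no hypersurface enclosing it has smaller area. The set $N\setminus D$ is connected, since adding a bounded component to $D$ would decrease the area. Theorem \ref{penrose} and \eqref{almost} give
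$$m(\gamma_f)\ge\frac12\Big(\frac{\alpha(f)}\omega\Big)^{\frac2p}\ge\frac12\mu^2-C_0\delta^{\frac2p},\qquad\mu:=\omega^{-\frac1p}\|f\|_{L^p}.$$

By Green's formula, $\cH f=a_f|y|^{2-n}+o(|y|^{2-n})$ with $a_f=\frac1{(n-2)\omega}\int_\Sigma f\,\de_\nu\ph$. H\"older's inequality gives $a_f\le\mu\ell$, where $\ell:=\frac1{n-2}\omega^{-1/s}\|\de_\nu\ph\|_{L^s}$. Therefore
$$m\big(\ph^{\frac4{n-2}}\gamma\big)=m(\gamma_f)-2a_f\ge\frac12\mu^2-2\mu\ell-C_0\delta^{\frac2p}\ge-2\ell^2-C_0\delta^{\frac2p}.$$
Letting $\delta\to0$ we obtain \eqref{zasineq}. \hfill$\square$

\section{Proof of Theorem \ref{main}}\label{secglobal}

Let $3\le n\le7$ and fix $x_0\in\de M$. By Theorem \ref{local} we may assume that $d(x_0)\ge\frac n2$. We bring $g$ to the form \eqref{gauge} with $h=O(|x|^{\lceil n/2\rceil})$, so that in particular $h=O(|x|^2)$. We use the notation of Section \ref{secrescale} with the real exponent
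$$d:=\frac{2n-1}4,\qquad\text{for which}\quad d>1\quad\text{and}\quad n-1<2d<n .$$
Our test function is $\eta F_0$. Set
$$W:=L^{-1}(\eta F_0),\qquad I_\eps(g):=\int_{\de M_\eps}(\de_\nu W)^s .$$
Since $S_0^s\|\eta F_0\|_{L^{q'}}^s\le I_0$, inequality \eqref{strict} follows if $I_\eps(g)>I_0$ for some $\eps$.

We first deduce from Theorem \ref{zas} that $I_\eps(g)\ge I_0-o(\eps^{n-1})$. We then show that, unless $M$ is conformal to the ball, a perturbation of $g$ in the interior lowers $I_\eps$ by a multiple of $\eps^{n-1}$. The first bound also applies to the perturbed metric, and the strict inequality for $g$ will follow.

\subsection{A lower bound: Comparison with the Green function}

\begin{lemma}\label{robin}
Let $\tilde g$ be a metric on $M$ with $\lambda_1(L_{\tilde g})>0$ which is Euclidean near an interior point $z_0$. Let $\Gamma=|z-z_0|^{2-n}+\beta+O(|z-z_0|)$ solve $L_{\tilde g}\Gamma=0$ in $M\setminus\{z_0\}$, with $\Gamma=0$ on $\de M$. Then
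$$-\beta\le\frac1{(n-2)^2}\Big(\frac1\omega\int_{\de M}(\de_\nu\Gamma)^s\Big)^{\frac2s}.$$
\end{lemma}

\begin{proof}
The metric $\gamma:=(\Gamma+\cP1)^{4/(n-2)}\tilde g$ on $M\setminus\{z_0\}$ is scalar-flat. It is asymptotically flat in the coordinates obtained by inversion about $z_0$. The function $\ph$ of Theorem \ref{zas} is $\Gamma/(\Gamma+\cP1)$, and $\ph^{4/(n-2)}\gamma=\Gamma^{4/(n-2)}\tilde g$ has mass $2\beta$. On the boundary $|\nabla\ph|_\gamma^s\,d\sigma_\gamma=(\de_\nu\Gamma)^sd\sigma_{\tilde g}$. So the claim is \eqref{zasineq}.
\end{proof}

\begin{prop}\label{lower}
We have $I_\eps(g)\ge I_0-C\eps^{2d}$ for small $\eps$.
\end{prop}

\begin{proof}
Replace $h_\eps$ by $\tilde h_\eps:=(1-\chi(z/4))h_\eps$, and let $\tilde L$ and $\tilde E$ be the corresponding operators. The new metric is Euclidean in $B_2^+$ and unchanged outside $B_4^+$. It has the same volume form, area form and normal as before. In the original scale these metrics are bounded in $C^2$ and converge to $g$ in $C^1$, because $h=O(|x|^2)$. Their first eigenvalues converge to $\lambda_1(L_g)$, so Lemma \ref{linear} applies to $\tilde L$ uniformly in $\eps$. Also \eqref{E1} holds for $\tilde E$ and $\tilde h_\eps$.

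The function $G_0$ of \eqref{G0} satisfies $-\Delta G_0=\frac\omega2\delta_{e_n}$, with $G_0=0$ and $\de_nG_0=\rho^{-n}$ on $\de\R^n_+$. Since $|z-e_n|^2=\rho^2-4z_n$, we have
\begin{equation}\label{gain}
|\nabla^j(G_0-W_0)|\le C\rho^{-n-j},\qquad|\nabla^j(V-U)|\le C\rho^{1-n-j}\qquad\text{for }|z|\ge2 .
\end{equation}
Thus each difference decays one order faster than $W_0$ and $U$, respectively.

Let $G:=\tilde L^{-1}(\frac\omega2\delta_{e_n})$, and write $W=\eta W_0+w$ and $G=\eta G_0+\tilde w$. Then $Lw=-EW_0$ and $\tilde L\tilde w=-\tilde EG_0$ are both $O(\theta\rho^{-n-1})$. Lemma \ref{linear} gives
\begin{equation}\label{ww}
\rho^{-1}(|w|+|\tilde w|)+|\nabla w|+|\nabla\tilde w|\le C\theta\rho^{-n}.
\end{equation}
Let $\zeta:=w-\tilde w$. Outside $B_4^+$ we have $L\zeta=E(G_0-W_0)=O(\theta\rho^{-n-2})$. In $B_4^+$ we have $L\zeta=O(\eps^d)$, by the Schauder estimates for $\tilde w$. Since $d>1$, Lemma \ref{linear} applies with $a=n+1-d$ and yields
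\begin{equation}\label{zeta}
\rho^{-1}|\zeta|+|\nabla\zeta|\le C\theta\rho^{-n-1}.
\end{equation}
We will also use that, as $2d<n$,
\begin{equation}\label{errors}
\eps^n+\int_{M_\eps}\theta^2\rho^{-2n}+\int_{\de M_\eps}\theta^2\rho^{1-2n}\le C\eps^{2d}.
\end{equation}

Apply Lemma \ref{robin} to $\Gamma=2(n-2)G$, for which $\beta=-2^{2-n}+2(n-2)\tilde w(e_n)$. Since
$$\frac\omega2\tilde w(e_n)=-\int G\,\tilde EG_0=O(\eps^d),$$
we obtain
\begin{equation}\label{zasG}
\int_{\de M_\eps}(\de_\nu G)^s\ge I_0\big(1-2^{n-1}(n-2)\tilde w(e_n)\big)^{\frac s2}\ge I_0+s(n-2)\int G\,\tilde EG_0-C\eps^{2d}.
\end{equation}

On the boundary $\de_\nu W-\de_\nu G=\de_\nu\zeta$, and \eqref{ww} gives $(\de_\nu G)^{s-1}=\eta U+O(\theta\rho^{2-n})$. By convexity, \eqref{zeta} and \eqref{errors},
$$I_\eps(g)\ge\int_{\de M_\eps}(\de_\nu G)^s+s\int_{\de M_\eps}\eta U(\de_\nu W-\de_\nu G)-C\eps^{2d}.$$
Now use \eqref{green}, together with $\int\eta^2UF_0=I_0+O(\eps^n)$ and $\frac\omega2U(e_n)=I_0$. We see that the last integral equals $\int G\,\tilde EU-\int W\,EU+O(\eps^n)$. Inserting \eqref{zasG} and recalling that $V=U+(n-2)G_0$, we arrive at
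\begin{equation}\label{final}
I_\eps(g)\ge I_0+s\int_{M_\eps}\big(G\,\tilde EV-W\,EU\big)-C\eps^{2d}.
\end{equation}

It remains to show that the integral in \eqref{final} is $O(\eps^{2d})$. By \eqref{E1} we can write
$$\eta E=L_1^{\eta h_\eps}+E_2,\qquad\eta\tilde E=L_1^{\eta\tilde h_\eps}+\tilde E_2 .$$
The operators $E_2$ and $\tilde E_2$ are $\cO(2d)$ and coincide outside $B_4^+$, while $\tilde E$ and $\tilde E_2$ vanish in $B_2^+$. By Lemma \ref{first}, the integral equals that of
$$\big(G_0\tilde E_2V-W_0E_2U\big)+\big(\tilde w\,\tilde EV-w\,EU\big).$$
In $B_4^+$ all four terms are $O(\eps^{2d})$. Outside $B_4^+$ the expression can be rewritten as
$$(G_0-W_0)E_2U+G_0E_2(V-U)-\zeta\,EU+\tilde w\,E(V-U).$$
Each of these terms is $O(\theta^2\rho^{-2n})$, by \eqref{gain}, \eqref{ww} and \eqref{zeta}. We conclude with \eqref{errors}.
\end{proof}

\subsection{The strict inequality}

We go back to the original scale and consider $P_\eps:=\eps^{1-n}W$ as a function on $(M,g)$. Then
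$$L_gP_\eps=2n\eps\,\chi\,|x+\eps e_n|^{-n-2},\qquad I_\eps(g)=\eps^{n-1}\int_{\de M}(\de_\nu P_\eps)^s .$$
By \eqref{ww} we have $|\nabla P_\eps|\le C\dist(\cdot,x_0)^{-n}$. By elliptic estimates there is a sequence $\eps\to0$, which we now fix, along which $P_\eps\to P$ in $C^\infty_{\rm loc}(M\setminus\{x_0\})$. The limit is non-negative, solves $L_gP=0$ and vanishes on $\de M\setminus\{x_0\}$. Again by \eqref{ww},
\begin{equation}\label{asymP}
P=x_n|x|^{-n}(1+o(1)),\qquad\de_\nu P=|x|^{-n}(1+o(1))\qquad\text{as }x\to0 .
\end{equation}
By the strong maximum principle and Hopf's lemma, $P>0$ in the interior and $\de_\nu P>0$ on $\de M\setminus\{x_0\}$.

Since $(s-1)n=n-2$, the function $(\de_\nu P)^{s-1}$ is integrable on $\de M$, and we can define
$$u:=\cP\big((\de_\nu P)^{s-1}\big).$$
This function is smooth and positive on $M\setminus\{x_0\}$. By \eqref{greenbounds} it satisfies $u\le C\dist(\cdot,x_0)^{2-n}$. We claim that
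\begin{equation}\label{asymu}
u=|x|^{2-n}(1+o(1))\quad\text{as }x\to0 .
\end{equation}
Indeed, any limit of $r^{n-2}u(rx)-|x|^{2-n}$ as $r\to0$ is harmonic in $\R^n_+$, bounded by $C|x|^{2-n}$, and zero on $\de\R^n_+\setminus\{0\}$. Its odd extension must be a multiple of $|x|^{2-n}$, and so it vanishes.

On $M\setminus\{x_0\}$ we set
$$\hat g:=u^{\frac4{n-2}}g,\qquad\ph:=\frac Pu .$$
Conformal covariance and the choice of the boundary values of $u$ give
\begin{equation}\label{hatg}
R_{\hat g}=0,\quad\Delta_{\hat g}\ph=0,\qquad\text{and}\qquad\ph=0,\quad|\nabla\ph|_{\hat g}=1\quad\text{on }\de M\setminus\{x_0\}.
\end{equation}
The next two lemmas follow the familiar principle that the equality case of a mass inequality leads to a static metric; compare \cite{Cor}.

\begin{lemma}\label{static}
If $\Theta(M,g)=\Theta_0$, then $\nabla^2_{\hat g}\ph=\ph\Ric_{\hat g}$.
\end{lemma}

\begin{proof}
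Let $k$ be a smooth symmetric trace-free endomorphism field with compact support in the interior of $M$. Set $g_\lambda:=g(e^{\lambda k}\cdot,\cdot)$ and $L_\lambda:=L_{g_\lambda}$. The metric $g_\lambda$ has the same volume form as $g$ and agrees with $g$ near $\de M$. So for small $|\lambda|$ it satisfies all the assumptions of this section, in the same chart.

The function $P_\eps$ associated with $g_\lambda$ is $P_\eps-v_{\lambda,\eps}$, where
$$v_{\lambda,\eps}:=L_\lambda^{-1}(L_\lambda-L_g)P_\eps\to v_\lambda:=L_\lambda^{-1}(L_\lambda-L_g)P\quad\text{in }C^1(M).$$
Dominated convergence, with majorant $C\dist(\cdot,x_0)^{2-n}$, shows that
$$\eps^{1-n}\big(I_\eps(g)-I_\eps(g_\lambda)\big)\to\mathcal E(\lambda):=\int_{\de M}\big((\de_\nu P)^s-|\de_\nu P-\de_\nu v_\lambda|^s\big).$$
Our assumption implies $I_\eps(g)\le I_0$, while Proposition \ref{lower} gives $I_\eps(g_\lambda)\ge I_0-o(\eps^{n-1})$. Hence $\mathcal E(\lambda)\le0=\mathcal E(0)$ for small $|\lambda|$, and so $\mathcal E'(0)=0$.

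Let $\dot L$ be the derivative of $L_\lambda$ at $\lambda=0$. It is formally self-adjoint and has compactly supported coefficients. By \eqref{green},
$$\frac1s\mathcal E'(0)=\int_{\de M}(\de_\nu P)^{s-1}\de_\nu L_g^{-1}\dot LP=\int_Mu\,\dot LP=\int_MP\,\dot Lu .$$
We have $L_\lambda u=c_n\hat R_\lambda u^{q-1}$, where $\hat R_\lambda$ is the scalar curvature of $\hat g(e^{\lambda k}\cdot,\cdot)$. The derivative of $\hat R_\lambda$ at $0$ is $\dive_{\hat g}\dive_{\hat g}k-\langle\Ric_{\hat g},k\rangle$. Therefore
$$0=\mathcal E'(0)=sc_n\int_M\big\langle\nabla^2_{\hat g}\ph-\ph\Ric_{\hat g},k\big\rangle\,dv_{\hat g}.$$
Since $k$ is arbitrary, the trace-free part of $\nabla^2_{\hat g}\ph-\ph\Ric_{\hat g}$ vanishes. Its trace vanishes by \eqref{hatg}.
\end{proof}

\begin{lemma}\label{rigid}
If $\nabla^2_{\hat g}\ph=\ph\Ric_{\hat g}$, then $(M,g)$ is conformally diffeomorphic to $\bar B$.
\end{lemma}

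\begin{proof}
On the boundary we have $\nabla^2_{\hat g}\ph=0$ and $|\nabla\ph|_{\hat g}=1$. So the boundary is totally geodesic for $\hat g$, and $\ph=t+O(t^3)$, where $t$ is the $\hat g$-distance from the boundary.

Let $\mathcal M$ be the $(n+1)$-manifold obtained from $(M\setminus\{x_0\})\times(\R/2\pi\mathbb Z)$ by collapsing the circles over the boundary. Equip it with the metric $\hat g+\ph^2d\vartheta^2$. By the preceding remarks, this metric is of class $C^{2,1}$ when $(t\cos\vartheta,t\sin\vartheta)$ are used as coordinates normal to the collapsed set. The warped product formulas, the hypothesis and $\Delta_{\hat g}\ph=0$ show that it is Ricci-flat. It is therefore smooth in harmonic coordinates \cite{DK}.

In the coordinates $y=x/|x|^2$, formulas \eqref{asymP} and \eqref{asymu} give
$$\hat g=\delta+o(1),\qquad\ph=y_n(1+o(1))\qquad\text{as }|y|\to\infty .$$
Hence $\mathcal M$ is complete and its asymptotic volume ratio is $1$. By the equality case of the Bishop-Gromov theorem, $\mathcal M$ is isometric to $\R^{n+1}$. The circle acts on it by isometries, with fixed set of codimension two, so it acts by rotations about an affine subspace. The quotient $(M\setminus\{x_0\},\hat g)$ is then a closed Euclidean half-space. This gives a conformal diffeomorphism $\Xi$ from $M\setminus\{x_0\}$ onto $\bar B\setminus\{-e_n\}$.

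By continuity, the Weyl and Cotton tensors of $g$ vanish at $x_0$ too. So a neighborhood of $x_0$ has a smooth conformal embedding into $\R^n$. By Liouville's theorem, near $x_0$ the map $\Xi$ is the composition of this embedding with a M\"obius transformation. Hence $\Xi$ extends to a conformal diffeomorphism from $M$ onto $\bar B$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main} (completed).}
If \eqref{strict} fails, then $\Theta(M,g)=\Theta_0$ by Theorem \ref{thmHWY}. Lemmas \ref{static} and \ref{rigid} then show that $(M,g)$ is conformally diffeomorphic to $\bar B$, and the Euclidean metric is an extremal. If \eqref{strict} holds, an extremal is provided by Theorem \ref{thmHWY}. \hfill$\square$

\appendix
\section{Appendix: Some linear estimates}

Consider a family of smooth metrics on $M$ which is bounded in $C^2$, uniformly positive definite, and satisfies $\lambda_1(L)\ge c>0$. Write $r=\dist(x,y)$ and $t(x)=\dist(x,\de M)$. The Dirichlet Green function of $L$ satisfies, uniformly in the family,
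\begin{equation}\label{greenbounds}
\begin{gathered}
0\le\mathcal G(x,y)\le Cr^{2-n}\min\Big\{1,\frac{t(x)}r\Big\}\min\Big\{1,\frac{t(y)}r\Big\},\\
|\nabla_x\mathcal G(x,y)|\le Cr^{1-n}\min\Big\{1,\frac{t(y)}r\Big\}.
\end{gathered}
\end{equation}
These bounds follow from $\mathcal G\le Cr^{2-n}$ and the boundary gradient estimate, applied in each variable; see \cite{GW}. In particular the Poisson kernel is at most $Ct(x)r^{-n}$. All these bounds are invariant under dilations of the metric, and they hold for $-\Delta$ on $\R^n_+$ as well.

\begin{lemma}\label{linear}
On $\R^n_+$, and on $M_\eps$ uniformly in $\eps$, the following hold.
\begin{itemize}
\item[(i)] If $0<a<n$ and $|F|\le\rho^{-a-1}$, then $\rho^{-1}|L^{-1}F|+|\nabla L^{-1}F|\le C\rho^{-a}$.
\item[(ii)] If $0\le a<n-1$ and $|f|\le\rho^{-a}$, then $|\cP f|\le C\rho^{-a}$.
\end{itemize}
\end{lemma}

\begin{proof}
The weight $\rho$ is comparable to $1+\dist(\cdot,x_0)$, and $t\le C\rho$. Fix $x$, set $R=\rho(x)$, and let $c>0$ be small. We estimate the kernel $R^{-1}\mathcal G+|\nabla_x\mathcal G|$ by \eqref{greenbounds} in three regions.
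\begin{itemize}
\item If $r\le cR$, the kernel is at most $Cr^{1-n}$, and $\rho(y)$ is comparable to $R$.
\item If $r>cR$ and $\rho(y)\le R/c$, the kernel is at most $CR^{-n}\rho(y)$.
\item If $\rho(y)>R/c$, the kernel is at most $C\rho(y)^{1-n}$.
\end{itemize}
In each region the integral against $\rho(y)^{-a-1}$ is at most $CR^{-a}$. We use $a<n$ in the second region and $a>0$ in the third. This proves (i).

For (ii) we split the boundary in the same way. The Poisson kernel has bounded integral in the first region. It is at most $CR^{1-n}$ in the second and at most $CR\rho(y)^{-n}$ in the third.
\end{proof}

Next let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain. The kernel of $\cD$ is finite dimensional, and the conformal Korn inequality
\begin{equation}\label{korn}
\min_{\cD Y=0}\|X-Y\|_{H^1(\Omega)}\le C\|\cD X\|_{L^2(\Omega)}
\end{equation}
holds; see \cite{Dain}. Thus the form $\int|\cD X|^2$ is coercive on $H^1(\Omega)$ up to a compact term. When $\Omega$ and $h$ are smooth, the method of difference quotients then shows that the minimizers of $\|h-\cD X\|_{L^2}$ are smooth up to the boundary.

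Finally let $b=\frac12(1-|y|^2)$. By \cite{BS}, every $\sigma\in C^1(\bar B)$ with mean zero satisfies
\begin{equation}\label{poincare}
\int_B|\sigma|^2\le C\int_Bb^2|\nabla\sigma|^2\le C\int_Bb|\nabla\sigma|^2 .
\end{equation}

\begin{lemma}\label{hardy}
For every $\sigma\in C^1(\bar B)$ we have
$$\int_B\frac{|\sigma|^2}{|y+e_n|}\le C\int_B\big(b|\nabla\sigma|^2+|\sigma|^2\big).$$
\end{lemma}

\begin{proof}
Let $r=|y+e_n|$. A computation gives
$$\dive\Big(\frac{b\,(y+e_n)}{r^2}\Big)=\frac{(n-1)b}{r^2}-\frac12,\qquad\dive\Big(\frac{b\,y}r\Big)=-\frac1r+O\Big(\frac b{r^2}\Big).$$
Both fields have length at most $b/r\le1$ and vanish on $\de B\setminus\{-e_n\}$. Multiply the first identity by $|\sigma|^2$, integrate by parts and use the Cauchy-Schwarz inequality. This bounds $\int_Bb\,r^{-2}|\sigma|^2$ by the right-hand side in the statement. The same argument applied to the second identity then gives the claim.
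\end{proof}

\end{document}
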